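\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ms}{\underline{|\sigma|}^2}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sec}{Sec}

\begin{document}

\title[Second fundamental form and complete intersections]{Projective manifolds with small second fundamental form and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ms$ be the mean squared length of the second fundamental form of an $n$-dimensional projective manifold. P.~Li classified the manifolds with $\ms\le 2n$. We extend the classification to the range $\ms<(1-\frac1{\sqrt2})\,n(n+1)$. Such a manifold is a complete intersection, a fibration whose general fiber is a complete intersection, the Grassmannian $G(2,5)$ or the spinor tenfold. The Cayley plane shows that the constant $1-\frac1{\sqrt2}=0.2928\ldots$ cannot be raised beyond $\frac5{17}=0.2941\ldots$. The main step is to prove that, with the same two exceptions, an embedded Fano manifold whose index with respect to the hyperplane class exceeds $(n+1)/\sqrt2$ is a complete intersection. As applications we obtain a sharp curvature criterion for complete intersections in small codimension and a gap theorem for K\"ahler--Einstein submanifolds.
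\end{abstract}

\maketitle

\section{Introduction}\label{s1}

We begin with the background of the problem. Give $\PP^{n+r}$ the Fubini--Study metric with holomorphic sectional curvature $1$. Let $M\subset\PP^{n+r}$ be a compact connected complex submanifold of dimension $n\geq1$, with hyperplane bundle $L$ and second fundamental form $\sigma$. Since the work of Ogiue (\cite{Og}), modelled on that of Simons for minimal submanifolds of spheres (\cite{Si}), it has been known that few $M$ have small $|\sigma|^2$. P.~Li (\cite[Theorem 2.1]{Li}) expressed the mean value $\ms$ of $|\sigma|^2$ through the degree and the sectional genus. His formula can be written as
\begin{equation}\label{formula}
\ms=n\,\frac{\big(K_M+(n+1)L\big)\cdot L^{n-1}}{L^n}.
\end{equation}
Using Fujita's results on sectional genus $0$ and $1$, he then listed all $M$ with $\ms\le 2n$.

The natural size of $|\sigma|^2$ is $n(n+1)$, because the scalar curvature of $M$ equals $n(n+1)-|\sigma|^2$. One would therefore like a classification in a range which is quadratic in $n$. Adjunction theory (\cite{Io}, \cite{Fu}, \cite{BS}) describes the manifolds with $\ms<kn$ for a few more small values of $k$. The obstacle to going further already appears when $K_M=-\iota L$, in which case $\ms=n(n+1-\iota)$. These Fano manifolds have been classified for $n+1-\iota\le3$ by Kobayashi--Ochiai, Fujita and Mukai (\cite{KO}, \cite{Fu}, \cite{Mu}). A quadratic range requires $n+1-\iota$ to be allowed to grow linearly with $n$.

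Ionescu and Russo (\cite{IR1}, \cite{IR2}) related Fano manifolds of high index to Hartshorne's conjecture on complete intersections (\cite{Har}), which they proved for manifolds cut out by quadrics. They proposed to recognize complete intersections from the variety of lines through a general point. This variety lies in Hartshorne's range exactly when $\iota\geq(2n+5)/3$, so their conjectures lead to the following statement.

\begin{conjecture}\label{conj}
An $n$-dimensional projective manifold with $K_M=-\iota L$ and $\iota\geq(2n+5)/3$ is a complete intersection.
\end{conjecture}

In arbitrary codimension, the criteria for complete intersections known to us restrict the defining equations (\cite{Fa}, \cite{IR2}) or the degree (\cite{BV}, \cite{BEL}). The most recent one is the solution in \cite{Deg} of the Barth--Ionescu conjecture, which concerns degree at most $n-1$. Here we treat all indices $\iota>(n+1)/\sqrt2$, with no hypothesis on the degree, the codimension or the equations. The degrees that occur can be exponentially large in $n$. This proves Conjecture \ref{conj} for $n\le25$, and in all dimensions with the slope $0.707\ldots$ in place of $2/3$. We do not settle the remaining interval $(2n+5)/3\le\iota\le(n+1)/\sqrt2$, whose first case is $(n,\iota)=(26,19)$.

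Section \ref{s2} contains the statements of the results, and Section \ref{s3} the facts that we quote. Two criteria for complete intersections are proved in Sections \ref{s4} and \ref{s5}. The classification is deduced in Section \ref{s6} and the corollaries in Section \ref{s7}.

\section{Main results}\label{s2}

Complete intersections may have linear equations, so linear subspaces are among them. Numerical equivalence is denoted by $\equiv$. We put
$$\Theta_n:=\Big(1-\frac1{\sqrt2}\Big)\,n(n+1).$$
Three homogeneous manifolds will play a special role.

\begin{example}\label{ex}
The Grassmannian $G(2,5)\subset\PP^9$, the spinor variety $S_{10}\subset\PP^{15}$ and the Cayley plane $E_6/P_1\subset\PP^{26}$ have $(n,\iota)=(6,5)$, $(10,8)$ and $(16,12)$. By (\ref{formula}) they have $\ms=12$, $30$ and $80$ respectively. Each has Picard number one, and none is a complete intersection.
\end{example}

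Our main result is the following classification.

\begin{theorem}\label{main}
Let $M\subset\PP^{n+r}$ be an $n$-dimensional projective manifold with $\ms<\Theta_n$. Then one of the following holds.
\begin{enumerate}
\item $M$ is a complete intersection of some type $(d_1,\ldots,d_c)$, and $\ms=n\sum(d_i-1)$.
\item In its linear span, $M$ is projectively equivalent to $G(2,5)\subset\PP^9$.
\item In its linear span, $M$ is projectively equivalent to $S_{10}\subset\PP^{15}$.
\item There is a morphism $\phi$ with connected fibers from $M$ onto a normal projective variety $B$ of dimension $b$, $0<b<n$, whose general fiber is a complete intersection in $\PP^{n+r}$ of some type $(d_1,\ldots,d_c)$. If $k:=b+\sum(d_i-1)$, then $K_M+(n+1-k)L=\phi^*A$ for an ample line bundle $A$ on $B$, and
$$\ms=n\Big(k+\frac{\phi^*A\cdot L^{n-1}}{L^n}\Big)>nk.$$
\end{enumerate}
\end{theorem}

\begin{remark}
(a) The hypothesis says that the mean scalar curvature of $M$ is more than $1/\sqrt2$ times that of $\PP^n$. We have $\Theta_n>2n$ for $n\geq6$, so in these dimensions the range of \cite{Li} is included. For any fixed $k$, the range $\ms\le kn$ is included as soon as $n+1>(2+\sqrt2)k$.

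(b) We have $\Theta_{16}=79.66\ldots$, while the Cayley plane has $\ms=80$ and is not in the list. So the theorem becomes false if $1-1/\sqrt2$ is replaced by any constant larger than $5/17$.

(c) Every projective manifold $B$ of positive dimension occurs in case (4), with fibers of any prescribed type. Indeed, scalar curvatures add under Segre products, so
$$\ms(F\times B)=\ms(F)+\ms(B)+2\dim F\dim B.$$
For complete intersections $F$ of fixed type, this grows only linearly with $\dim F$.
\end{remark}

Theorem \ref{main} rests on two results about Fano manifolds.

\begin{theorem}\label{codim}
Let $X\subset\PP^N$ be a projective manifold with $K_X\equiv-\iota L$. If $2\iota\geq N+2$, then $X$ is a complete intersection.
\end{theorem}

This bound is sharp, since $2\iota=N+1$ for $G(2,5)$ and $S_{10}$. The second result does not involve the ambient dimension.

\begin{theorem}\label{fano}
Let $X\subset\PP^N$ be an $n$-dimensional projective manifold with $K_X\equiv-\iota L$. If $\iota>(n+1)/\sqrt2$, then $X$ is a complete intersection, or is projectively equivalent in its linear span to $G(2,5)\subset\PP^9$ or $S_{10}\subset\PP^{15}$.
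\end{theorem}

We give three applications. The first is a curvature criterion in the direction of Hartshorne's conjecture.

\begin{corollary}\label{cor1}
An $n$-dimensional projective manifold in $\PP^{n+r}$ with $\ms<\frac12n(n-r+1)$ is a complete intersection. For $G(2,5)$ and $S_{10}$ the two sides are equal.
\end{corollary}

Loi and Zedda conjectured that compact K\"ahler--Einstein submanifolds of projective space are homogeneous. This was recently proved for surfaces in \cite{LC}. The second application confirms it in every dimension when $|\sigma|^2<\Theta_n$.

\begin{corollary}\label{cor2}
Assume that the induced metric of $M$ is Einstein, as is the case when $|\sigma|^2$ is constant and $b_2(M)=1$. If $|\sigma|^2<\Theta_n$, then $M$ is congruent to the standard $\PP^n$, quadric $Q^n$, $G(2,5)$ or $S_{10}$. In particular, if $n\neq6,10$ and $|\sigma|^2>n$, then $|\sigma|^2\geq\Theta_n$.
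\end{corollary}

The third application was announced in the Introduction.

\begin{corollary}\label{cor3}
Conjecture \ref{conj} holds if $n+1-\iota\le7$, and in particular if $n\le25$.
\end{corollary}

\section{Preliminaries}\label{s3}

All varieties are complex, and manifolds are connected and of positive dimension. Let $X\subset\PP^N=\PP(V)$ be a projective manifold of dimension $n$ and codimension $c$. We write $H=c_1(L)$ and $F(k)=F\otimes L^k$. The embedded tangent space at $x$ is $\mathbb T_xX=\PP(\widehat T_x)$, and the normal bundle is $\NN_X$. The bundle
$$E:=\NN_X(-1)$$
is the quotient of $V\otimes\OO_X$ with fibers $V/\widehat T_x$. It is globally generated, and $\det E=K_X+(n+1)L$.

\subsection{Projective geometry}
Let $\Sec X$ be the secant variety. The following facts can be found in \cite[Chapter 3]{La} and \cite{Za}.

\begin{theorem}\label{classical}
\begin{enumerate}
\item (Barth, Larsen) The map $H^i(\PP^N,\CC)\to H^i(X,\CC)$ is bijective for $i\le n-c$. If $n-c\geq2$, then $\operatorname{Pic}X=\ZZ L$.
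\item (Zak) If $X$ is nondegenerate, the locus along which a hyperplane is tangent to $X$ has dimension at most $c-1$.
\item (Terracini) For general $x,y\in X$, the span of $\mathbb T_xX$ and $\mathbb T_yX$ has dimension $\dim\Sec X$.
\item (Fulton--Hansen) If $\dim\Sec X\le2n$, then $\Sec X=\bigcup_{x\in X}\mathbb T_xX$.
\item (Lefschetz) If $X$ is a complete intersection, then $\pi_i(\PP^N,X)=0$ for $i\le n$.
\end{enumerate}
\end{theorem}

\subsection{Cones of lines}\label{cones}
Let $T$ be a reduced and irreducible closed family of lines of $X$ through a point $x$. Its union is a cone $C(T)\subset X$ of dimension $\dim T+1$. Let $\pi:U\to T$ be the universal $\PP^1$-bundle and $\rho:U\to X$ the evaluation map, which is birational onto $C(T)$.

The bundle $U$ has two disjoint sections. One is $\Sigma_0=\rho^{-1}(x)$. The other is the preimage $\Sigma_\infty$ of a hyperplane not containing $x$, and we use it to regard $T$ as a subvariety of $X$. The line bundle $\OO(\Sigma_\infty-\Sigma_0)$ is trivial on the fibers of $\pi$. Restricting it to $\Sigma_\infty$ gives
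\begin{equation}\label{sections}
\OO(\Sigma_\infty-\Sigma_0)=\pi^*(L|_T).
\end{equation}
If $T$ is an irreducible component of the variety of lines through $x$ and $\ell\in T$, then deformation theory (\cite[II.1]{Ko}) gives
\begin{equation}\label{dimT}
\dim C(T)\geq-K_X\cdot\ell-1.
\end{equation}

\subsection{Rational curves and Fano manifolds}
Suppose that $K_X\equiv-\iota L$ with $\iota>(n+1)/2$. By Mori's theorem (\cite[V.1.6]{Ko}), every point lies on a rational curve of anticanonical degree at most $n+1$, and such a curve must be a line. Hence $\iota\in\ZZ$. As the Picard group of a Fano manifold has no nonzero numerically trivial element, $K_X=-\iota L$. We call
$$q:=n+1-\iota$$
the \emph{coindex}. Thus $\det E=L^q$, and (\ref{dimT}) reads $\dim C(T)\geq n-q$. We have $q\geq0$, with equality only for linear subspaces. A complete intersection of type $(d_1,\ldots,d_c)$ has $q=\sum(d_i-1)$.

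\begin{theorem}\label{fanofacts}
Let $X$ be as in the preceding paragraph.
\begin{enumerate}
\item (\cite{Wi}) If $\iota>n/2+1$, then $\operatorname{Pic}X=\ZZ L$.
\item (\cite[Corollary 3.16]{HK}) If $\operatorname{Pic}X=\ZZ L$, $n\geq3$ and $\iota>(2n+1)/3$, then two general points of $X$ are joined by a connected chain of two lines in $X$.
\item (\cite{KO}, \cite{Fu}, \cite{Mu}) Suppose that $q=1$, or that $q=2$ and $n\geq6$, or that $q=3$ and $n\geq10$. Then the complete linear system $|L|$ embeds $X$ as a complete intersection, as $G(2,5)\subset\PP^9$ or as $S_{10}\subset\PP^{15}$.
\end{enumerate}
\end{theorem}

Finally we recall the theorem of Miyaoka and Mori (\cite{MM}, \cite[II.5.8]{Ko}).

\begin{theorem}\label{MM}
Let $M$ be an $n$-dimensional projective manifold, $D$ a nef divisor and $\Gamma\subset M$ an irreducible curve with $K_M\cdot\Gamma<0$. Then each point of $\Gamma$ lies on a rational curve $C$ with
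$$D\cdot C\le2n\,\frac{D\cdot\Gamma}{-K_M\cdot\Gamma}.$$
\end{theorem}

\section{Proof of Theorem \ref{codim}}\label{s4}

Passing to the linear span preserves the hypothesis. We may therefore assume that $X$ is nondegenerate, and also that $c\geq2$. The hypothesis implies $\iota>(n+1)/2$ and can be rewritten as
\begin{equation}\label{hyp}
n\geq2q+c.
\end{equation}
The proof consists of four lemmas. The first three show that $\NN_X$ has the Chern classes of a sum of line bundles, and the fourth constructs the equations of $X$.

For a nonzero vector bundle $F$ on $X$, let $e(F)$ be the smallest integer occurring in the splitting type of $F$ on some line of $X$. The first lemma uses the most special lines, an idea that goes back to the splitting theorems of \cite{BV} and \cite{Ty}.

\begin{lemma}\label{lowest}
Let $F$ be a vector bundle with $c_1(F)\in\ZZ H$. Put $e=e(F)$, and let $\delta$ be the degree of $F(-e)$ on a line. Then there is a family $T$ as in \S\ref{cones} such that $\dim C(T)\geq n-q-\delta$ and $\rho^*(F^*(e))$ has a nowhere vanishing section.
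\end{lemma}

\begin{proof}
After twisting we may take $e=0$. Choose a line $\ell_0$, a nonzero section of $F^*|_{\ell_0}$ and a point $x\in\ell_0$. On every line, $F^*$ is a sum of line bundles of degree $\le0$, so its nonzero sections vanish nowhere. In particular the value $\xi\in F_x^*$ of the chosen section is nonzero.

Let $T_0$ be a component of the variety of lines through $x$ which contains $\ell_0$. For all $\ell\in T_0$ we have $h^0(F^*|_\ell(-x))=0$ and $h^1(F^*|_\ell(-x))=\delta$. Hence $\mathcal R=R^1\pi_*(\rho^*F^*(-\Sigma_0))$ is locally free of rank $\delta$ and commutes with base change. Restriction to $\Sigma_0$ gives an exact sequence
$$0\to\pi_*\rho^*F^*\to F_x^*\otimes\OO_{T_0}\to\mathcal R .$$
The image of $\xi$ is a section of $\mathcal R$ vanishing at $\ell_0$. Let $T$ be an irreducible component of its zero set. Then $\dim T\geq\dim T_0-\delta$, which gives the dimension bound. The same sequence over $T$ shows that $\xi$ extends to a section of $\rho^*F^*$. This section is nonzero on each line of the family, so it vanishes nowhere.
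\end{proof}

For $c>q$, the use of Zak's theorem in the next lemma should be compared with \cite[Proposition 3.1]{MMT}.

\begin{lemma}\label{ample}
We have $e(\NN_X)\geq2$. In particular $c\le q$.
\end{lemma}

\begin{proof}
As $E$ is globally generated, $e(E)\geq0$. Suppose that $e(E)=0$. Lemma \ref{lowest} with $\delta=q$ gives a cone $C(T)$ of dimension at least $n-2q\geq c$ and a nonzero section of $\rho^*E^*\subset V^*\otimes\OO_U$. Since $U$ is integral and projective, this section is a constant linear form. Its hyperplane is tangent to $X$ along $C(T)$, contrary to Theorem \ref{classical}(2). So $e(E)\geq1$. As $E$ has rank $c$ and degree $q$ on lines, $c\le q$.
\end{proof}

\begin{lemma}\label{chern}
There are integers $2\le d_1\le\cdots\le d_c$ such that the total Chern class of $\NN_X$ is $\prod_{i=1}^c(1+d_iH)$ in $H^*(X,\CC)$.
\end{lemma}

\begin{proof}
Put $F=\NN_X(-2)$. By Lemma \ref{ample} and (\ref{hyp}), $2c\le2q\le n-c$. By Theorem \ref{classical}(1), each $c_k(F)$ is then a multiple of $H^k$. So
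$$c(F)=\prod_{i=1}^c(1+a_iH),\qquad a_i\in\CC,$$
and we must show that the $a_i$ are nonnegative integers.

Let $T$ be a component of the variety of lines through a point $x$. Then
$$\dim T\geq n-q-1\geq q+c-1\geq q+1.$$
On each line, $F$ is a sum of line bundles of nonnegative degrees adding up to $q-c$. Thus $\rho^*F(-\Sigma_\infty)$ and $\rho^*F(-\Sigma_0)$ have no higher direct images, and $W=\pi_*(\rho^*F(-\Sigma_\infty))$ is a vector bundle of rank $q-c$. By (\ref{sections}), $\pi_*(\rho^*F(-\Sigma_0))=W(1)$. Restriction to the two sections gives exact sequences of vector bundles on $T$:
\begin{equation}\label{two}
\begin{gathered}
0\to W\to\pi_*\rho^*F\to F|_T\to0,\\
0\to W(1)\to\pi_*\rho^*F\to F_x\otimes\OO_T\to0 .
\end{gathered}
\end{equation}
With $h=H|_T$, they imply
\begin{equation}\label{chW}
(\exp(h)-1)\ch(W)=\sum_{i=1}^c\big(\exp(a_ih)-1\big).
\end{equation}

We now work in the graded ring $\mathcal A=H^{\rm even}(T,\CC)/\{\alpha: h\alpha=0\}$. Since $h^{q+1}\neq0$ on $T$, the classes $1,h,\ldots,h^q$ are nonzero in $\mathcal A$. By (\ref{chW}), the image of $\ch(W)$ in $\mathcal A$ is a polynomial in $h$. The same then holds for the Chern classes of $W$, so in $\mathcal A$ we can write
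$$c(W)=\prod_{j=1}^{q-c}(1+b_jh),\qquad c(W(1))=\prod_{j=1}^{q-c}\big(1+(b_j+1)h\big),\qquad b_j\in\CC.$$
By (\ref{two}), $c(F|_T)\,c(W)=c(W(1))$. Both sides have degree at most $q$ in $h$, so this is an identity of polynomials. We obtain an equality of multisets with $q$ elements,
\begin{equation}\label{multi}
\{a_1,\ldots,a_c,\,b_1,\ldots,b_{q-c}\}=\{\underbrace{0,\ldots,0}_{c},\,b_1+1,\ldots,b_{q-c}+1\}.
\end{equation}
Reducing modulo $\ZZ$ and cancelling the $b_j$, we see that all $a_i$ are integers. If $q>c$, a number $b_j$ of smallest real part is not of the form $b_k+1$, so it is $0$. In all cases, then, every element on the right of (\ref{multi}) has nonnegative real part. Hence $a_i\geq0$, and we put $d_i=a_i+2$.
\end{proof}

Note that $\sum(d_i-1)=q$. The self-intersection formula $c_c(\NN_X)=(\deg X)H^c$ gives $\deg X=\prod d_i$. Let $X'\subset\PP^N$ be a smooth complete intersection of type $(d_1,\ldots,d_c)$. By Riemann--Roch, $X$ and $X'$ have the same Hilbert polynomial. Both are Fano, so Kodaira vanishing gives $h^0(\OO_X(t))=h^0(\OO_{X'}(t))$ for $t\geq0$. As $X'$ is projectively normal, the homogeneous ideals satisfy
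\begin{equation}\label{ideal}
\dim(I_X)_t\geq\dim(I_{X'})_t\qquad(t\geq0).
\end{equation}
A comparison of this kind is also used in \cite{Deg}.

\begin{lemma}\label{equations}
For $0\le k\le c$ there are $f_1,\ldots,f_k\in I_X$ of degrees $d_1,\ldots,d_k$ such that
\begin{enumerate}
\item the map $(df_1,\ldots,df_k):\NN_X\to\bigoplus_{i\le k}L^{d_i}$ is surjective;
\item its kernel $F_k$ has only summands of degree $\geq2$ on every line;
\item $f_1,\ldots,f_k$ is a regular sequence generating a prime ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that (1) implies (3). By (1), the scheme $Y=\{f_1=\cdots=f_k=0\}$ is smooth of codimension $k$ at every point of $X$, so only one of its irreducible components meets $X$. But every component has codimension at most $k\le n$ and therefore meets $X$. Thus $Y$ is an irreducible and generically reduced complete intersection, and (3) follows from unmixedness. Note also that $F_k$ is the normal bundle of $X$ in $Y$.

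We now use induction on $k$. The case $k=0$ is Lemma \ref{ample}. Suppose that $f_1,\ldots,f_k$ have been found, with $k<c$, and put $d=d_{k+1}$ and $e=e(F_k)\geq2$.

We have $c(F_k)=\prod_{i>k}(1+d_iH)$. The degree of $F_k(-e)$ on a line is at most $\sum_{i>k}(d_i-2)\le q-c$. Lemma \ref{lowest} provides a cone of dimension at least $n-2q+c\geq c$ over which $\rho^*(F_k^*(e))$ has a nowhere vanishing section. Its top Chern class $\prod_{i>k}(e-d_i)\,\rho^*H^{c-k}$ is therefore zero, whereas $\rho^*H^{c-k}\neq0$. So $e$ is one of $d_{k+1},\ldots,d_c$, and
\begin{equation}\label{ed}
e\geq d.
\end{equation}

In degree $d$, the ideal $(f_1,\ldots,f_k)$ has the same dimension as the ideal generated by the first $k$ equations of $X'$. This is less than $\dim(I_{X'})_d$. By (\ref{ideal}) there is an $f\in(I_X)_d$ which does not vanish on $Y$. Let $j\geq1$ be the order of $f|_Y$ along $X$. Its leading term is a nonzero section of $(\operatorname{Sym}^jF_k^*)(d)$. Since lines cover $X$, this section is nonzero on some line, and so $d-je\geq0$. By (\ref{ed}), $j=1$. In other words, the map
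$$\psi=df|_{F_k}:F_k\to L^d$$
is not zero.

By (\ref{ed}) again, the restriction of $\psi$ to any line is either zero or a split surjection. Suppose that $\psi$ vanishes at a point $z$, and choose a point $x$ at which it does not. Then $\psi$ vanishes on all lines through $z$, and at no point of a line through $x$. We get two disjoint cones in $\PP^N$, each of dimension at least $n-q$. This is impossible, because $2(n-q)\geq n+c=N$ by (\ref{hyp}).

Hence $\psi$ is surjective, and $f_{k+1}=f$ satisfies (1). On every line $F_{k+1}=\ker\psi$ is a direct summand of $F_k$, which gives (2).
\end{proof}

For $k=c$, the forms $f_1,\ldots,f_c$ define an integral scheme of dimension $n$ containing $X$. This scheme is $X$, and Theorem \ref{codim} is proved.

\section{Proof of Theorem \ref{fano}}\label{s5}

Since $n+1=\iota+q$, the hypothesis is equivalent to
\begin{equation}\label{silver}
\iota>(1+\sqrt2)\,q.
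\end{equation}
We argue by induction on $n$. If $q=0$, then $X$ is linear, and this covers $n\le2$. So let $q\geq1$, and hence $n\geq3$.

Replace $\PP^N$ by the span of $X$, and then project isomorphically from points outside the secant variety for as long as possible. All manifolds in the conclusion of the theorem are linearly normal. If the conclusion holds for the image, then no projection has taken place. We may therefore assume that
$$\Sec X=\PP^N,\qquad N=n+c.$$
By Theorem \ref{codim} we may also assume that (\ref{hyp}) fails, that is,
\begin{equation}\label{large}
c\geq n-2q+1=\iota-q>\sqrt2\,q.
\end{equation}
The next three lemmas show that $X$ is then $G(2,5)$ or $S_{10}$.

\begin{lemma}\label{small}
If $q\le3$, then $X$ is $G(2,5)\subset\PP^9$ or $S_{10}\subset\PP^{15}$.
\end{lemma}

\begin{proof}
By (\ref{silver}), $n\geq6$ if $q=2$ and $n\geq10$ if $q=3$. So Theorem \ref{fanofacts}(3) applies. The embedding by $|L|$ has codimension at least $c>q$, whereas a nondegenerate complete intersection has codimension at most $q$. In the two remaining cases (\ref{large}) gives $c\geq3$ and $c\geq5$ respectively, so the given embedding is the one defined by $|L|$.
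\end{proof}

\begin{lemma}\label{polar}
There is a submanifold $R\subset X$ of dimension $n'=n-c\geq1$ whose normal bundle in $X$ is $E|_R$. Its index and coindex are
$$\iota'=\iota-q,\qquad q'=2q-c,$$
and they satisfy $\iota'>\sqrt2\,q>(1+\sqrt2)\,q'$.
\end{lemma}

\begin{proof}
By (\ref{silver}) we have $\iota>q+1$. Equivalently, $\iota>n/2+1$, or $n-2q\geq1$. Also $(n+1)/\sqrt2>(2n+1)/3$. By Theorem \ref{fanofacts}(1) and (2), two general points $x,y\in X$ are the vertices of two cones of lines, each of dimension at least $n-q$, which meet. As $X$ is smooth, their intersection has dimension at least $n-2q$. It is contained in $\mathbb T_xX\cap\mathbb T_yX$, so Terracini's lemma gives
$$N\le2n-(n-2q)<2n.$$
In particular $n-c\geq1$. By Theorem \ref{classical}(4), the tangent spaces of $X$ cover $\PP^N$.

A vector $v\in V$ defines a section of $E$ with zero set $\{x\in X: v\in\widehat T_x\}$, and we have just seen that this set is nonempty. Since $V$ generates $E$, the zero scheme is smooth of codimension $c$ for general $v$. Let $R$ be one of its connected components. Its normal bundle in $X$ is $E|_R$, and adjunction gives $K_R=-(\iota-q)L|_R$. Hence $q'=n-c+1-\iota'=2q-c$. Finally (\ref{large}) gives $\iota'>\sqrt2q$ and
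$$(1+\sqrt2)q'<(1+\sqrt2)(2-\sqrt2)q=\sqrt2q.\qedhere$$
\end{proof}

The last step is a divisibility argument in topological $K$-theory. It extends the one by which Nash (\cite{Na}) reproved Russo's divisibility theorem (\cite{Ru}) for manifolds whose entry loci are quadrics.

\begin{lemma}\label{ktheory}
The case $q\geq4$ does not occur.
\end{lemma}

\begin{proof}
Suppose that $q\geq4$. By Lemma \ref{polar}, the induction hypothesis applies to $R$. We have $\iota'\geq6$, so $R$ is not $G(2,5)$. If $\iota'=8$, then $q\le5$, and (\ref{large}) gives $q'\le2q-\iota'\le2$. So $R$ is not $S_{10}$ either. Thus $R$ is a complete intersection of codimension $2c$ in $\PP^N$, and
$$\NN_R(-1)=\bigoplus_{i=1}^{2c}L^{\eta_i}|_R,\qquad\eta_i\geq0,\qquad\sum\eta_i=q'.$$
The normal bundle sequence of $R\subset X\subset\PP^N$, twisted by $L^{-1}$, is
$$0\to E(-1)|_R\to\NN_R(-1)\to E|_R\to0.$$
Therefore, in the topological $K$-theory of $R$,
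\begin{equation}\label{K}
(1+[L]^{-1})\,[E]=\sum_{i=1}^{2c}[L]^{\eta_i}.
\end{equation}

Put $a=n'$ if $q'=0$, and $a=\lfloor\iota'/2\rfloor$ if $q'\geq1$. We claim that there is a continuous map $\PP^a\to R$ which pulls $L$ back to $\OO(1)$. If $q'=0$, then $R$ is a linear $\PP^a$. If $q'\geq1$, then $2a\le\iota'\le n'$. By Theorem \ref{classical}(5), a linear embedding $\PP^a\to\PP^N$ is then homotopic to a map into $R$. This proves the claim.

We have $K(\PP^a)=\ZZ[t]/(t-1)^{a+1}$ with $t=[\OO(1)]$. So $t\mapsto-1$ defines a ring homomorphism $K(\PP^a)\to\ZZ/2^{a+1}$. It sends the pullback of the left side of (\ref{K}) to $0$. It sends that of the right side to $2(c-s)$, where $s$ is the number of odd $\eta_i$. As $s\le q'<c$, the integer $c-s$ is a positive multiple of $2^a$. Hence
\begin{equation}\label{power}
2^a\le c=2q-q'.
\end{equation}

We compare this with $2q<\sqrt2\,\iota'$. If $q'=0$, then $a=\iota'-1\geq5$ and $2^a<\sqrt2(a+1)$, which is false. If $q'\geq1$ and $a\geq4$, then $2^a<\sqrt2(2a+1)$, which is also false. The remaining case is $q'\geq1$ and $a=3$. Then $\iota'\le7$, so $q=4$, and (\ref{power}) gives $8\le7$.
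\end{proof}

Lemmas \ref{small} and \ref{ktheory} finish the induction, and Theorem \ref{fano} is proved.

\section{Proof of Theorem \ref{main}}\label{s6}

Put $\mu=-K_M\cdot L^{n-1}/L^n$. By (\ref{formula}) we have $\ms=n(n+1-\mu)$, so the hypothesis is
\begin{equation}\label{mu}
\mu>(n+1)/\sqrt2.
\end{equation}
Let $\tau$ be the least real number such that $D=K_M+\tau L$ is nef. Then $\tau\geq\mu$. By the cone theorem (\cite[Chapter 3]{KM}) there is a rational curve $\ell_0$ with $D\cdot\ell_0=0$ and $-K_M\cdot\ell_0\le n+1$. By (\ref{mu}), $\ell_0$ is a line and $\tau=-K_M\cdot\ell_0$ is an integer $\geq2$. The base point free theorem gives a morphism $\phi:M\to B$ with connected fibers onto a normal projective variety, and an ample line bundle $A$ on $B$ with $D=\phi^*A$.

\begin{lemma}\label{fiber}
We have $\dim B<n$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ is birational. Fix $z\in\ell_0$. By (\ref{dimT}), the deformations of $\ell_0$ through $z$ sweep out a cone $Z$ of dimension at least $\tau-1$, which $\phi$ contracts to a point. In particular $2\le\tau\le n$.

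Choose $x\in M$ outside the exceptional locus of $\phi$, and outside the loci of those components of the variety of lines which do not cover $M$. We claim that every line $\ell$ through $x$ satisfies
\begin{equation}\label{Dline}
D\cdot\ell\geq2\tau-n-2.
\end{equation}
Indeed, $D\cdot\ell>0$, and some deformation of $\ell$ passes through $z$. Let $T$ be a component of the variety of lines through $z$ which contains this deformation. The line bundle $\rho^*\big(D-(D\cdot\ell)L\big)$ is trivial on the fibers of $\pi$ and on $\Sigma_0$, hence trivial. So $D$ is positive on every curve in $C(T)$, and the nonempty set $C(T)\cap Z$ is finite. It follows that $(-K_M\cdot\ell-1)+(\tau-1)\le n$, which is (\ref{Dline}).

Now apply Theorem \ref{MM} to a smooth linear curve section of $M$ through $x$. It gives a rational curve $C\ni x$ with
\begin{equation}\label{DC}
D\cdot C\le2n\,\frac{\tau-\mu}{\mu}.
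\end{equation}
Choose $C$ of least degree among the rational curves through $x$ satisfying (\ref{DC}). Then $-K_M\cdot C\le n+1$. Otherwise bend and break would degenerate $C$ into a sum of at least two rational curves, one of which contains $x$, and this one would satisfy (\ref{DC}) because $D$ is nef.

If $L\cdot C\geq2$, then $D\cdot C\geq2\tau-n-1$. If $C$ is a line, we have (\ref{Dline}). In both cases (\ref{DC}) yields $2\tau+n-2\le2n\tau/\mu$. Since $2\le\tau\le n$, we conclude that
$$\mu\le\frac{2n\tau}{2\tau+n-2}\le\frac{2n^2}{3n-2}\le\frac23(n+1).$$
This contradicts (\ref{mu}).
\end{proof}

If $B$ is a point, then $K_M=-\tau L$. Theorem \ref{fano} and (\ref{formula}) give one of the cases (1), (2) and (3).

Otherwise $b=\dim B$ satisfies $0<b<n$. A general fiber $F$ of $\phi$ is a manifold of dimension $n-b$ with $K_F=-\tau L|_F$, and Theorem \ref{fano} applies to it. If $F$ were $G(2,5)$ or $S_{10}$, then $n+1<\sqrt2\,\tau$ would give $n\le6$ or $n\le10$ respectively, contrary to $b>0$. So $F$ is a complete intersection, of type $(d_1,\ldots,d_c)$ say, and
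$$\tau=n-b+1-\sum(d_i-1)=n+1-k.$$
Substituting $K_M+(n+1)L=\phi^*A+kL$ in (\ref{formula}) gives the formula in case (4). The number $\phi^*A\cdot L^{n-1}$ is positive because $b>0$. This proves Theorem \ref{main}.

\section{Proof of Corollaries \ref{cor1}, \ref{cor2} and \ref{cor3}}\label{s7}

\subsection{Proof of Corollary \ref{cor1}}
If $n-r\le1$, then $\ms<n$, and $M$ is linear by \cite[Theorem 2.4]{Li}. If $n-r\geq2$, Theorem \ref{classical}(1) gives $K_M=-\iota L$ for an integer $\iota$. By (\ref{formula}) the hypothesis becomes $2\iota>n+r+1$, and Theorem \ref{codim} applies. The last assertion follows from Example \ref{ex}. \qed

\subsection{Proof of Corollary \ref{cor2}}
If $|\sigma|^2$ is constant, so is the scalar curvature, and the Ricci form is harmonic. If moreover $b_2(M)=1$, the Ricci form is then a constant multiple of the K\"ahler form.

Now let the metric be Einstein. Then $|\sigma|^2$ is constant and $K_M\equiv-\iota L$, with $\iota>(n+1)/\sqrt2$ by (\ref{formula}). Hano (\cite{Han}) proved that a complete intersection whose induced metric is Einstein is a linear subspace or a quadric. By Theorem \ref{fano}, $(M,L)$ is therefore isomorphic to one of the four Hermitian symmetric spaces in the statement, with its standard polarization. By the uniqueness of K\"ahler--Einstein metrics (\cite{BM}), the isomorphism can be chosen to be an isometry. By Calabi's rigidity theorem (\cite{Ca}), $M$ is congruent to the standard model. The four models have $|\sigma|^2=0$, $n$, $12$ and $30$, which gives the last assertion. \qed

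\subsection{Proof of Corollary \ref{cor3}}
The inequality $\iota\geq(2n+5)/3$ is equivalent to $\iota\geq2q+3$. For $q\le7$ it implies (\ref{silver}), and it fails for $G(2,5)$ and $S_{10}$. So Theorem \ref{fano} gives the conclusion. The inequality is also equivalent to $n\geq3q+2$, so $n\le25$ forces $q\le7$. \qed

\begin{thebibliography}{MMT}

\bibitem[BM]{BM} S. Bando and T. Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10 (1987), 11--40.

\bibitem[BV]{BV} W. Barth and A. Van de Ven, \emph{A decomposability criterion for algebraic 2-bundles on projective spaces}, Invent. Math. 25 (1974), 91--106.

\bibitem[BS]{BS} M. Beltrametti and A. Sommese, \emph{The Adjunction Theory of Complex Projective Varieties}, de Gruyter, 1995.

\bibitem[BEL]{BEL} A. Bertram, L. Ein and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991), 587--602.

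\bibitem[Ca]{Ca} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953), 1--23.

\bibitem[Deg]{Deg} \emph{On projective varieties of degree less than their dimension}, preprint, arXiv:2612.15357.

\bibitem[Fa]{Fa} G. Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981), 393--401.

\bibitem[Fu]{Fu} T. Fujita, \emph{Classification Theories of Polarized Varieties}, Cambridge Univ. Press, 1990.

\bibitem[Han]{Han} J. Hano, \emph{Einstein complete intersections in complex projective space}, Math. Ann. 216 (1975), 197--208.

\bibitem[Har]{Har} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

\bibitem[HK]{HK} J.-M. Hwang and S. Kebekus, \emph{Geometry of chains of minimal rational curves}, J. Reine Angew. Math. 584 (2005), 173--194; arXiv:math/0403352.

\bibitem[Io]{Io} P. Ionescu, \emph{Generalized adjunction and applications}, Math. Proc. Cambridge Philos. Soc. 99 (1986), 457--472.

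\bibitem[IR1]{IR1} P. Ionescu and F. Russo, \emph{Manifolds covered by lines, defective manifolds and a restricted Hartshorne Conjecture}, arXiv:0909.2763.

\bibitem[IR2]{IR2} P. Ionescu and F. Russo, \emph{Manifolds covered by lines and the Hartshorne Conjecture for quadratic manifolds}, Amer. J. Math. 135 (2013), 349--360.

\bibitem[KO]{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973), 31--47.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[Li]{Li} P. Li, \emph{The rigidity on the second fundamental form of projective manifolds}, arXiv:1902.05348.

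\bibitem[LC]{LC} A. Loi and M. Caib\u{a}r, \emph{Projectively induced K\"ahler--Einstein surfaces}, arXiv:2609.22832.

\bibitem[MMT]{MMT} S. Marchesi, A. Massarenti and S. Tafazolian, \emph{Covered by lines and conic connected varieties}, arXiv:1105.5918.

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986), 65--69.

\bibitem[Mu]{Mu} S. Mukai, \emph{Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. U.S.A. 86 (1989), 3000--3002.

\bibitem[Na]{Na} O. Nash, \emph{$K$-theory, LQEL manifolds and Severi varieties}, Geom. Topol. 18 (2014), 1245--1260.

\bibitem[Og]{Og} K. Ogiue, \emph{Differential geometry of Kaehler submanifolds}, Adv. Math. 13 (1974), 73--114.

\bibitem[Ru]{Ru} F. Russo, \emph{Varieties with quadratic entry locus, I}, Math. Ann. 344 (2009), 597--617.

\bibitem[Si]{Si} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

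\bibitem[Ty]{Ty} A. N. Tyurin, \emph{Finite-dimensional bundles on infinite varieties}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976), 1248--1268.

\bibitem[Wi]{Wi} J. Wi\'sniewski, \emph{On a conjecture of Mukai}, Manuscripta Math. 68 (1990), 135--141.

\bibitem[Za]{Za} F. L. Zak, \emph{Tangents and Secants of Algebraic Varieties}, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
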